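\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Xkd}{X_{k,d}}
\newcommand{\Cc}{\mathcal{C}_c}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dist}{dist}
\def\bq{\begin{quotation}}
\def\eq{\end{quotation}}

\begin{document}

\title{Null Recurrence and a Local Limit Theorem\\ on Affine Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

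\begin{abstract}
Let $\mu$ be a Zariski dense probability measure with compact support on the
affine group of $\R^d$. Benoist and Bru\`ere proved that the space $\Xkd$ of
affine $k$-planes carries a $\mu$-stationary probability measure exactly when
the Lyapunov exponent $\lambda_{k+1}$ is negative. We describe the walk at the
threshold $\lambda_{k+1}=0$. It is almost surely recurrent, its trajectories
merge at a stretched exponential speed, and it has a unique stationary Radon
measure $\nu$ up to scalars. The mass of the ball of radius $R$ is
$\log R+O(1)$, and $\sqrt n\,\mu^{*n}*\delta_x$ converges to an explicit
multiple of $\nu$. For symmetric $\mu$, the walk is almost surely recurrent
if and only if $2k+1\geq d$.
\end{abstract}

{\footnotesize\tableofcontents}

%1
\section{Introduction}

\subsection{Almost Sure Recurrence and Radon Measures}

Let $\mu$ be a probability measure on a real algebraic group $G$ which acts
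continuously on a locally compact space $X$. We equip $B=G^{\N^*}$ with the
measure $\beta=\mu^{\otimes\N^*}$, write $\E$ for the expectation, and set
$L_n=b_n\cdots b_1$ for $b\in B$. The random walk started at $x$ is the
sequence $(L_nx)$. Its Markov operator is $Pf(x)=\int_G f(gx)\dd\mu(g)$, and
its law at time $n$ is $P^n(x,\cdot)=\mu^{*n}*\delta_x$. We call $\mu$
\emph{Zariski dense} when the semigroup $\Gamma$ generated by its support is
Zariski dense in $G$.

\begin{df}
The walk is \emph{almost surely recurrent} if, for every $x\in X$, the
sequence $(L_nx)$ almost surely has an accumulation point in $X$. It is
\emph{transient} if, for every $x\in X$, this sequence almost surely has none.
A Radon measure $\nu$ on $X$, finite or not, is \emph{stationary} if
$\mu*\nu=\nu$.
\end{df}

A walk with no stationary probability measure may still be almost surely
recurrent. One then wants to know whether it has a canonical infinite
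stationary measure, and whether this measure governs the laws
$\mu^{*n}*\delta_x$. For homogeneous spaces of semisimple groups, almost sure
recurrence was characterized by Bru\`ere \cite{Bru}. We answer these questions
for the affine Grassmannians.

\subsection{The Critical Walk on $\Xkd$}

In this section $G$ is either $\mathrm{GL}(d,\R)\ltimes\R^d$ with $d\geq1$, or
$\mathrm{SL}(d,\R)\ltimes\R^d$ with $d\geq 2$. For $0\leq k<d$, it acts on the
space $\Xkd$ of $k$-dimensional affine subspaces of $\R^d$. Let
$\varsigma_1(g)\geq\dots\geq\varsigma_d(g)$ be the singular values of the
linear part of $g$. The Lyapunov exponents are
$\lambda_p=\lim\frac1n\E\log\varsigma_p(L_n)$.

Suppose that $\mu$ is Zariski dense and has compact support. The main theorem
of Benoist and Bru\`ere \cite[Thm 1.3]{BB} is a dichotomy. If
$\lambda_{k+1}<0$, the means $\frac1n\sum_{j\leq n}\mu^{*j}*\delta_x$ converge
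to the unique stationary probability measure. If $\lambda_{k+1}\geq0$, they
converge to $0$. The first case was studied further by Aoun and Guivarc'h
\cite{AG}, and Aoun and Sert \cite{AS} have since classified stationary
\emph{probability} measures on all projective spaces. These results do not
separate $\lambda_{k+1}=0$ from $\lambda_{k+1}>0$.

We measure the position of $x\in\Xkd$ by
\[
h(x)=\tfrac12\log\bigl(1+\dist(0,x)^2\bigr),
\]
and we let $\rho$ be the distance on $\Xkd$ induced by the Pl\"ucker embedding
(see Chapter \ref{secpassage}). For $\sigma>0$ and $t>0$, we set
\begin{equation}\label{eqp}
p_t(u)=\sqrt{\frac{2}{\pi\sigma^2t}}\;\exp\Bigl(-\frac{u^2}{2\sigma^2t}\Bigr).
\end{equation}
On $[0,\infty)$, this is the density at time $t$ of a reflected Brownian
motion with variance parameter $\sigma^2$. Our main result is the following.

\begin{thm}\label{thmgrass}
Let $\mu$ be a Zariski dense probability measure with compact support on $G$,
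and let $0\leq k<d$ be such that $\lambda_{k+1}=0$. Then the limit
$\sigma^2=\lim\frac1n\E\,(\log\varsigma_{k+1}(L_n))^2$ exists and is positive,
and the following hold on $X=\Xkd$.\\
a) There is a compact set $K\subset X$ such that, for every $x\in X$, almost
surely $L_nx\in K$ for infinitely many $n$.\\
b) For all $x,y\in X$ and $0<\eps<1/2$, almost surely, for all large $n$,
\[
\rho(L_nx,L_ny)\leq\exp(-n^{1/2-\eps}).
\]
c) Up to a scalar, there is exactly one non-zero stationary Radon measure
$\nu$ on $X$. It can be normalized so that
\[
\nu\{h\leq r\}=r+O(1)\qquad(r\to\infty).
\]
d) With this normalization, for every continuous function $f$ with compact
support on $X$,
\[
\lim_{n\to\infty}\ \sup_{x\in X}\ \sqrt n\;
\bigl|\,P^nf(x)-p_n(h(x))\,\nu(f)\,\bigr|=0 .
\]
In particular $\sigma\sqrt{\pi n/2}\;\mu^{*n}*\delta_x$ converges vaguely to
$\nu$ for every $x$.
\end{thm}

No density or non-arithmeticity assumption is made, and $\mu$ may have finite
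support.

The closest earlier results concern the action on points, that is $k=0$. For
$d=1$, recurrence, local contraction and uniqueness of $\nu$ are due to
Babillot, Bougerol and \'Elie \cite{BBE}, and the logarithmic tail of $\nu$ to
Buraczewski \cite{Bur}. Le Page and Peign\'e \cite{LPP} proved local limit
theorems for absolutely continuous measures with scalar linear part. For
$d\geq2$, Aoun, Brofferio and Peign\'e proved recurrence in \cite{ABP1}, and
recently local contraction and uniqueness of $\nu$ in \cite{ABP2}. They need
only moment conditions where we assume compact support, and their contraction
holds along every linear form, so Theorem \ref{thmgrass} does not contain
their results. For positive matrices, uniqueness is proved in \cite{BPP}, and
Grama, Mentemeier and Xiao \cite{GMX} bound the mass of large annuli above and
below by constants.

To our knowledge, all four assertions of Theorem \ref{thmgrass} are new for
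$k\geq1$. For $k=0$ and $d\geq2$, the speed in $b)$, the asymptotic in $c)$ and
the local limit theorem $d)$ are new.

The dichotomy of \cite{BB} now becomes a trichotomy. Its two non-critical
cases follow from known results.

\begin{cor}\label{cortri}
Let $\mu$ be Zariski dense with compact support. The walk on $\Xkd$ is\\
a) transient if $\lambda_{k+1}>0$, and then $\frac1nh(L_nx)\to\lambda_{k+1}$
almost surely;\\
b) almost surely recurrent, with an infinite stationary measure, if
$\lambda_{k+1}=0$;\\
c) almost surely recurrent, with a stationary probability measure, if
$\lambda_{k+1}<0$.
\end{cor}

\begin{cor}\label{corsym}
If moreover $\mu$ is symmetric, the walk on $\Xkd$ is almost surely recurrent
if and only if $2k+1\geq d$. Theorem \ref{thmgrass} applies exactly when
$d=2k+1$.
\end{cor}

\begin{proof}
As in \cite[Cor. 1.4]{BB}, the exponents are distinct and
$\lambda_p=-\lambda_{d+1-p}$. Thus $\lambda_{k+1}$ has the sign of $d-2k-1$.
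\end{proof}

In $\R^3$, for example, such a symmetric walk is transient on points, null
recurrent on lines and positive recurrent on planes. We also obtain the
behavior of occupation times.

\begin{cor}\label{corocc}
In the setting of Theorem \ref{thmgrass}, let $x\in X$ and let
$f,f_1\in\Cc(X)$ with $\nu(f_1)\neq0$. Then
\[
\frac{\sum_{j<n}f(L_jx)}{\sum_{j<n}f_1(L_jx)}\to\frac{\nu(f)}{\nu(f_1)}
\ \text{ almost surely},\qquad
\frac1{\sqrt n}\sum_{j<n}f(L_jx)\to\frac{2\nu(f)}{\sigma}\,|\mathcal N|
\ \text{ in law},
\]
where $\mathcal N$ is a standard Gaussian variable.
\end{cor}

\subsection{The Critical Walk on $X_{V,W}$}

We prove these results in the linear setting introduced in \cite{BB}. Let $V$
be a Euclidean space and $W$ a non-zero proper subspace. We identify $W'=V/W$
with $W^\perp$ and write vectors as $v=w+w'$. On
$X_{V,W}=\PP(V)\smallsetminus\PP(W)$ we set
\[
h([v])=\log\frac{\|v\|}{\|w'\|},\qquad
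\rho([v_1],[v_2])=\frac{\|v_1\wedge v_2\|}{\|v_1\|\,\|v_2\|}.
\]
The function $h$ is continuous, non-negative and proper. An element $g$ of
$\mathrm{GL}(V)$ which preserves $W$ has a block form
$g=\left(\begin{smallmatrix}a_g&c_g\\0&d_g\end{smallmatrix}\right)$. We write
$A_n=a_{L_n}$ and $D_n=d_{L_n}$, and we denote by $\lambda_W$ and
$\lambda_{W'}$ the top Lyapunov exponents of these two products. A
representation is \emph{proximal} if some non-zero multiples of elements of
its image converge to an endomorphism of rank one.

\begin{thm}\label{thmlin}
Let $G\subset\mathrm{GL}(V)$ be a Zariski connected algebraic group which
preserves $W$. Assume that\\
$(H1)$ the representations $W$ and $W'$ of $G$ are irreducible and proximal;\\
$(H2)$ they are not isomorphic;\\
$(H3)$ no complement of $W$ in $V$ is $G$-invariant.\\
Let $\mu$ be a Zariski dense probability measure with compact support on $G$
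such that $\lambda_W=\lambda_{W'}$. Then the limit
$\sigma^2=\lim\frac1n\E\,(\log(\|A_n\|/\|D_n\|))^2$ exists and is positive.
Assertions $a)$ to $d)$ of Theorem \ref{thmgrass}, and Corollary \ref{corocc},
hold on $X=X_{V,W}$.
\end{thm}

\subsection{Plan of the Proof}

Chapter \ref{secpassage} reduces the statements on $\Xkd$ to Theorem
\ref{thmlin}.

In Chapter \ref{secrec}, we modify $h$ by a bounded function to get a strictly
subharmonic function $\Phi$. Its drift $P\Phi-\Phi$ dominates the error made in
comparing its increments with those of a martingale (Proposition
\ref{propheight}). The rest of the paper is built on this function. It first
gives recurrence, by the method of Lamperti \cite{Lam}.

In Chapter \ref{secheat}, we compose the heat kernel with $\Phi$. The drift of
$\Phi$ has the right sign to act as a reflecting boundary condition. This gives
the sharp bound $P^n(x,\{h\leq r\})\leq Cr/\sqrt n$ (Proposition
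\ref{propheat}). The telescoping and bootstrap used there are in the spirit of
Bolthausen's work on martingales \cite{Bol}.

In Chapter \ref{secmerge}, an exponential supermartingale built from $\Phi$
shows that every vector of $V$ grows at least as fast as $\|A_n\|$. From this
we get the speed at which trajectories merge (Corollary \ref{corspeed}).

In Chapter \ref{secnu}, we construct $\nu$, prove its uniqueness and compute
its growth. Deducing uniqueness from contraction by a ratio ergodic theorem is
a classical argument, see \cite{BBE} and \cite{PW}.

Chapter \ref{seclimit} contains the limit theorems. The published results that
we use are stated in Appendix \ref{secapp}.

%2
\section{From $X_{V,W}$ to the Affine Grassmannians}\label{secpassage}
\bq
We derive Theorem \ref{thmgrass} and Corollaries \ref{cortri} and \ref{corocc}
from Theorem \ref{thmlin}, using the embedding of \cite{BB}.
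\eq

Let $V=\Lambda^{k+1}\R^{d+1}$ and $W=\Lambda^{k+1}\R^d$, so that
$W'\simeq\Lambda^k\R^d$. Write $x\in\Xkd$ as $u+\mathrm{span}(u_1,\dots,u_k)$,
with the $u_i$ orthonormal and orthogonal to $u$, and send it to the line
spanned by $v=u_1\wedge\dots\wedge u_k\wedge(u+e_{d+1})$. By
\cite[Prop. 2.1]{BB}, this identifies $\Xkd$ equivariantly with a closed subset
of $X_{V,W}$. By the same proposition, $(H1)$, $(H2)$, $(H3)$ hold for the
Zariski closure of the image of $G$, and
$\lambda_W-\lambda_{W'}=\lambda_{k+1}$. (We excluded
$\mathrm{SL}(1,\R)\ltimes\R$ because $(H2)$ fails for it.) Since
$\|v\|^2=1+\|u\|^2$ and $\|w'\|=1$, the two definitions of $h$ agree. Moreover
$\|a_g\|/\|d_g\|=\varsigma_{k+1}(g)$.

\begin{proof}[Proof of Theorem \ref{thmgrass} and Corollary \ref{corocc}]
Apply Theorem \ref{thmlin}. Assertion $d)$, used with a point $x\in\Xkd$, shows
that $\nu$ is carried by the closed invariant set $\Xkd$. A stationary Radon
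measure on $\Xkd$ is also one on $X_{V,W}$, and every function in $\Cc(\Xkd)$
extends to a function in $\Cc(X_{V,W})$. All the assertions therefore restrict
to $\Xkd$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cortri}]
By $(H1)$ and $(H3)$, the only invariant subspaces of $V$ are $0$, $W$ and $V$.
For $v\notin W$, Theorem \ref{thmFK} shows that, almost surely,
$\frac1n\log\|L_nv\|\to\max(\lambda_W,\lambda_{W'})$ and
$\frac1n\log\|D_nw'\|\to\lambda_{W'}$. This gives $a)$. Assertion $b)$ is part
of Theorem \ref{thmgrass}. If $\lambda_{k+1}<0$, then \cite[Thm 1.3]{BB} gives
the stationary probability measure and, for each $\eps>0$, a compact set $K$
with $\beta(L_nx\in K)\geq1-\eps$ for large $n$. With probability at least
$1-\eps$, the walk then visits $K$ infinitely often. This gives $c)$.
\end{proof}

%3
\section{Almost Sure Recurrence}\label{secrec}
\bq
In this chapter we build the subharmonic function $\Phi$ (Proposition
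\ref{propheight}) and prove that the walk is recurrent (Proposition
\ref{proprec}).
\eq

From now on the hypotheses of Theorem \ref{thmlin} are in force. We write
$X=X_{V,W}$ and $K_r=\{h\leq r\}$. The letters $C$ and $c$ denote positive
constants which may change from line to line. Unless otherwise stated, they
depend only on $\mu$, $V$ and $W$. Since $\mu$ has compact support, $P$
preserves $\Cc(X)$, and $|h(gx)-h(x)|\leq C$ for $g\in\Supp\mu$.

\subsection{The Walk at Infinity}
\bq
Far from the compact sets, the increments of $h$ are given by a cocycle over a
compact space. We center this cocycle and check that its variance is positive.
\eq

Let $Z=\PP(W)\times\PP(W')$, with the sum of the two projective distances,
still denoted by $\rho$. The group $G$ acts on $Z$ through $(a_g,d_g)$, and
\[
s(g,z)=\log\frac{\|a_gw\|}{\|w\|}-\log\frac{\|d_gw'\|}{\|w'\|},
\qquad z=([w],[w']),
\]
is a cocycle. By Theorem \ref{thmLP}, there is $\gamma\in(0,1]$ such that
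\begin{equation}\label{eqLP}
\E\,\rho(L_nz,L_nz')^\gamma\leq Ce^{-cn}\rho(z,z')^\gamma\qquad(z,z'\in Z).
\end{equation}
Let $\nu_Z$ be a stationary probability measure on $Z$. If $f$ is
$\gamma$-H\"older on $Z$, then \eqref{eqLP} shows that
$\sum_{n\geq0}(P^nf-\nu_Z(f))$ converges in H\"older norm. Its sum $u$ solves
$u-Pu=f-\nu_Z(f)$.

By Furstenberg's formula, the function $\bar s=\int s(g,\cdot)\dd\mu(g)$
satisfies $\nu_Z(\bar s)=\lambda_W-\lambda_{W'}=0$. So there is a
$\gamma$-H\"older function $\varphi$ with $\varphi-P\varphi=\bar s$. The
cocycle
\[
s_0(g,z)=s(g,z)+\varphi(gz)-\varphi(z)
\]
then satisfies $\int s_0(g,z)\dd\mu(g)=0$ for all $z$. This is the usual
centering of a cocycle, see \cite{BQ}. We set
\[
q(z)=\int s_0(g,z)^2\dd\mu(g),\qquad\sigma^2=\nu_Z(q),
\]
and choose a $\gamma$-H\"older function $\varphi_2$ with
$\varphi_2-P\varphi_2=q-\sigma^2$. For each $z\in Z$, the sequences
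\begin{equation}\label{eqmart}
M_n=s_0(L_n,z)\qquad\text{and}\qquad M_n^2+\varphi_2(L_nz)-n\sigma^2
\end{equation}
are martingales, and the first one has bounded increments. We will see after
Corollary \ref{cornorm} that $\sigma^2$ is the limit in Theorem \ref{thmlin}.

For an orthonormal basis $(e_i)$ of $W$, one has
$\|\Lambda^2a\|\leq\|a\|^2\sum_{i<j}\rho([ae_i],[ae_j])$. The same holds in
$W'$, so \eqref{eqLP} gives
\begin{equation}\label{eqgap}
\E\Bigl(\frac{\|\Lambda^2A_n\|}{\|A_n\|^2}\Bigr)^{\gamma}
+\E\Bigl(\frac{\|\Lambda^2D_n\|}{\|D_n\|^2}\Bigr)^{\gamma}\leq Ce^{-cn}.
\end{equation}

\begin{lem}
One has $\sigma>0$.
\end{lem}

\begin{proof}
Suppose that $\sigma=0$. Then $s_0$ vanishes on $\Supp\mu\times\Supp\nu_Z$. As
$\Supp\nu_Z$ is $\Gamma$-invariant, $s_0$ vanishes on
$\Gamma\times\Supp\nu_Z$, and $s$ is bounded there. By irreducibility, the two
projections of $\Supp\nu_Z$ span $W$ and $W'$. Hence
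\begin{equation}\label{eqcomp}
C^{-1}\|d_g\|\leq\|a_g\|\leq C\|d_g\|\qquad(g\in\Gamma).
\end{equation}
By \eqref{eqgap} and \eqref{eqcomp}, there are $g_n\in\Gamma$ such that
$(a_{g_n},d_{g_n})/\|a_{g_n}\|$ converges to a pair of rank one endomorphisms
$\pi=f(\cdot)u$ and $\pi'=f'(\cdot)u'$. Let $g\in\Gamma$. Applying
\eqref{eqcomp} to $(g_ng)^m$ and letting $n\to\infty$, we see that the norms of
\[
(\pi a_g)^m=f(a_gu)^{m-1}\pi a_g\qquad\text{and}\qquad
(\pi'd_g)^m=f'(d_gu')^{m-1}\pi'd_g
\]
are comparable, uniformly in $m$. Therefore $f(a_gu)^2=f'(d_gu')^2$. This
identity extends to $G$, which is an irreducible variety. After changing the
sign of $f'$ if needed, we get $f(a_gu)=f'(d_gu')$ for all $g\in G$. So the
$G$-orbit of $(u,u')$ spans a proper subspace of the direct sum
$W\oplus W'$. This is impossible, because by $(H1)$ and $(H2)$ the only proper
invariant subspaces of this direct sum are $0$, $W$ and $W'$.
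\end{proof}

\subsection{A Taylor Formula}
\bq
We express the action of $P$ on functions of the height as a second order
differential operator, up to controlled errors.
\eq

For $x=[w+w']\in X$, set $z(x)=([w],[w'])\in Z$. When $w=0$, we replace $[w]$
by a fixed point of $\PP(W)$. For $g\in\Supp\mu$ and $x\in X$,
\begin{equation}\label{eqapprox}
|h(gx)-h(x)-s(g,z(x))|+\rho(z(gx),g\,z(x))\leq Ce^{-h(x)}.
\end{equation}
Indeed, the left side is bounded. When $h(x)$ is large, one has
$\|c_gw'\|+\|d_gw'\|\leq Ce^{-h(x)}\|a_gw\|$ and $\|w'\|\leq 2e^{-h(x)}\|w\|$,
and \eqref{eqapprox} follows.

\begin{df}
A \emph{height} is a Borel function $\Phi$ on $X$ such that $\Phi-h$ is
bounded. Its \emph{drift} is $\psi_\Phi=P\Phi-\Phi$, and its \emph{defect} is
\[
e_\Phi(x)=e^{-\gamma h(x)}
+\int|\Phi(gx)-\Phi(x)-s_0(g,z(x))|\dd\mu(g).
\]
\end{df}

Note that $|\psi_\Phi|\leq e_\Phi$. By \eqref{eqapprox}, the height
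$\Phi_0=h+\varphi\circ z$ has defect $e_{\Phi_0}\leq Ce^{-\gamma h}$.

\begin{lem}\label{lemtaylor}
Let $\Phi$ be a height, and let $\ell$ be a bound for $|\Phi(gx)-\Phi(x)|$ on
$\Supp\mu\times X$. Let $F$ be of class $\mathcal C^3$ on an interval
containing $[\inf\Phi-\ell,\infty)$, and set
\[
F[\Phi]=F(\Phi)+\tfrac12F''(\Phi)\,\varphi_2\circ z .
\]
There is a constant $C_1$, which depends on $\ell$ but not otherwise on $\Phi$
or $F$, such that
\[
\Bigl|PF[\Phi]-F[\Phi]-F'(\Phi)\psi_\Phi-\frac{\sigma^2}2F''(\Phi)\Bigr|
\leq C_1\Bigl(|F''(\Phi)|\,e_\Phi+\sup_{|u-\Phi|\leq\ell}|F'''(u)|\Bigr).
\]
\end{lem}

\begin{proof}
Fix $x$ and put $\Delta=\Phi(gx)-\Phi(x)$. Up to an error
$O(\sup_{|u-\Phi|\leq\ell}|F'''(u)|)$, the difference
$F[\Phi](gx)-F[\Phi](x)$ equals
\[
F'(\Phi)\Delta
+\tfrac12F''(\Phi)\bigl(\Delta^2+\varphi_2(z(gx))-\varphi_2(z(x))\bigr).
\]
We integrate in $g$. The mean of $\Delta$ is $\psi_\Phi(x)$, and that of
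$\Delta^2$ is $q(z(x))+O(e_\Phi(x))$. By \eqref{eqapprox}, the mean of
$\varphi_2(z(gx))-\varphi_2(z(x))$ is $\sigma^2-q(z(x))+O(e^{-\gamma h(x)})$.
\end{proof}

\subsection{Finding a Subharmonic Height}
\bq
We correct $\Phi_0$ twice, first near infinity and then on a compact set. The
second correction uses the absence of a stationary probability measure.
\eq

\begin{prop}\label{propheight}
There are a height $\Phi$ and constants $C_0,\eta>0$ such that the drift
$\psi=\psi_\Phi$ satisfies
\[
0<e_\Phi\leq C_0\,\psi\qquad\text{and}\qquad\psi\leq Ce^{-\eta h}.
\]
\end{prop}

\begin{proof}
{\bf First step.} Let $F(u)=e^{-\omega u}$ with $0<\omega<\gamma$. By Lemma
\ref{lemtaylor},
\[
PF[\Phi_0]-F[\Phi_0]=e^{-\omega\Phi_0}
\bigl(\tfrac12\sigma^2\omega^2+O(\omega^3)+O(e^{-\gamma h})\bigr),
\]
with constants independent of $\omega$. Fix $\omega$ so small that the term
$O(\omega^3)$ is at most $\sigma^2\omega^2/4$ in absolute value. The height
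$\Phi_1=\Phi_0+F[\Phi_0]$ and its drift $\psi_1$ then satisfy, for some compact
set $K$,
\[
|\psi_1|\leq e_{\Phi_1}\leq Ce^{-\omega h}\ \text{ on }X,\qquad
\psi_1\geq ce^{-\omega h}\ \text{ on }X\smallsetminus K.
\]

{\bf Second step.} For $0<\theta<1$, consider the Markov operator
$Q_\theta=(1-\theta)\sum_{j\geq0}\theta^jP^j$. For $f\in\Cc(X)$ one has
$|Q_\theta Pf-Q_\theta f|\leq2(1-\theta)\|f\|_\infty$. So, if $\theta_i\to1$
and $x_i\in X$, every vague limit of $Q_{\theta_i}(x_i,\cdot)$ is a finite
stationary measure. By Theorem \ref{thmBB} it is zero. Hence
$\sup_xQ_\theta(x,K_r)\to0$ for each $r$, and $\inf_XQ_\theta\Phi_1\to\infty$
as $\theta\to1$. We fix $\theta$ such that the bounded function
\[
\chi=Q_\theta\Phi_1-\Phi_1=\sum_{j\geq0}\theta^{j+1}P^j\psi_1
\]
is at least $1$ on $K$. It satisfies
\begin{equation}\label{eqchi}
\chi=\theta(\psi_1+P\chi).
\end{equation}
Outside $K$ we have $\chi\geq\theta\inf\chi$, so $\inf\chi$ cannot be negative.
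Then \eqref{eqchi} gives $\chi\geq\theta\psi_1$, and therefore
$\chi\geq ce^{-\omega h}$ on all of $X$. Using \eqref{eqchi} once more, we get
$P\chi\leq C\chi$.

Set $\Phi=\Phi_1+\chi$. By \eqref{eqchi}, its drift is
$\psi=(\theta^{-1}-1)\chi$. Its defect satisfies
\[
e_\Phi\leq e_{\Phi_1}+P\chi+\chi\leq C\chi.
\]
Finally, let $\ell_0$ bound the increments of $h$, and choose
$\eta\in(0,\omega]$ with $\theta e^{\eta\ell_0}<1$. Since
$|P^j\psi_1|\leq Ce^{j\eta\ell_0}e^{-\eta h}$, we have
$\chi\leq Ce^{-\eta h}$.
\end{proof}

We fix this height $\Phi$ for the rest of the paper. We let $\ell$ bound the
increments of $\Phi$ and of the martingales $M_n$. Adding a constant to $\Phi$
does not change $\psi$, $e_\Phi$, $\ell$, $C_0$ or $C_1$. We may therefore
assume that
\begin{equation}\label{eqshift}
\Phi\geq\max(1+\ell,\ \|\varphi_2\|_\infty,\ C_0C_1).
\end{equation}

\subsection{Return Times}
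\bq
We prove assertion $a)$, with an estimate that will be used in Chapter
\ref{seclimit}.
\eq

\begin{prop}\label{proprec}
There is $r_0>0$ such that the time $T_x=\inf\{n\geq0\mid L_nx\in K_{r_0}\}$
satisfies
\[
\beta(T_x>n)\leq C(1+h(x))^{1/2}\,n^{-1/4}\qquad(x\in X,\ n\geq1).
\]
In particular, from every starting point, the walk almost surely visits
$K_{r_0}$ infinitely often.
\end{prop}

\begin{proof}
Let $J=F[\Phi]$ with $F(u)=\sqrt u$. By \eqref{eqshift}, one has
$\frac12\sqrt\Phi\leq J\leq2\sqrt\Phi$. Lemma \ref{lemtaylor} gives
\[
PJ-J=-\tfrac18\sigma^2\Phi^{-3/2}+O(e^{-\eta h})+O(\Phi^{-5/2}).
\]
So $PJ-J\leq-c\,\Phi^{-3/2}$ outside some $K_{r_0}$. Let $\tau$ be the first
time $j$ at which $L_jx\in K_{r_0}$ or $\Phi(L_jx)>\sqrt n$. Then
\[
\E\,J(L_{\tau\wedge n}x)+c\,n^{-3/4}\,\E(\tau\wedge n)\leq J(x).
\]
Hence each of the events $\{\tau>n\}$ and
$\{\tau\leq n,\ \Phi(L_\tau x)>\sqrt n\}$ has probability at most
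$CJ(x)n^{-1/4}$. Their union contains $\{T_x>n\}$. The last assertion follows
from the Markov property.
\end{proof}

%4
\section{Comparison with the Heat Kernel}\label{secheat}
\bq
In this chapter we bound the transition probabilities, and we prove a local
limit theorem for slowly varying test functions (Proposition \ref{propheat}).
\eq

\subsection{An Approximate Solution}
\bq
We show that $p_t[\Phi]$ nearly solves the heat equation of the walk, and that
the main error has a sign.
\eq

For real $t\geq1$, set $H_t=p_t[\Phi]$ and $E_t=e^{-h/\sqrt t}$.

\begin{lem}\label{lemheat}
For $t\geq1$ and $r\geq 1$, one has
\begin{align}
|H_t-p_t\circ h|&\leq Ct^{-1}E_t,\label{eqH0}\\
\mathbf 1_{K_r}&\leq Cr\,(H_{r^2}+Cr^{-2}E_{r^2}),\label{eqH1}\\
PH_t-H_{t+1}&\leq Ct^{-2}E_t,\label{eqH2}\\
|PH_t-H_{t+1}|&\leq Ct^{-2}E_t+Ct^{-3/2}e^{-\eta h/2}.\label{eqH3}
\end{align}
\end{lem}

\begin{proof}
For $i\leq4$ and $t'\in[t,t+1]$, and for $u$ at bounded distance from $h(x)$,
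we have $|p_{t'}^{(i)}(u)|\leq Ct^{-(i+1)/2}E_t(x)$. This gives \eqref{eqH0}.
Then \eqref{eqH1} follows, because $p_{r^2}\geq c/r$ on $[0,r]$.

Since $\partial_tp_t=\frac12\sigma^2p_t''$, the same bounds give
$H_{t+1}-H_t=\frac12\sigma^2p_t''(\Phi)+O(t^{-5/2}E_t)$. With Lemma
\ref{lemtaylor} and Proposition \ref{propheight}, we obtain
\[
|PH_t-H_{t+1}-p_t'(\Phi)\psi|\leq C_0C_1|p_t''(\Phi)|\,\psi+Ct^{-2}E_t .
\]
Now
\[
p_t'(u)=-\frac{u}{\sigma^2t}\,p_t(u),\qquad
|p_t''(u)|\leq\Bigl(\frac1{\sigma^2t}+\frac{u^2}{\sigma^4t^2}\Bigr)p_t(u).
\]
The function $\Phi^2\psi$ is bounded and $\Phi\psi\leq Ce^{-\eta h/2}$. This
proves \eqref{eqH3}, and also
\[
PH_t-H_{t+1}\leq\frac{C_0C_1-\Phi}{\sigma^2t}\,p_t(\Phi)\,\psi+Ct^{-2}E_t.
\]
The first term on the right is non-positive by \eqref{eqshift}, which proves
\eqref{eqH2}.
\end{proof}

\subsection{Bounding the Transition Probabilities}
\bq
We sum the errors of Lemma \ref{lemheat} along the walk.
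\eq

Let $r_1\geq1$, and let $m$ be a measure on $X$ such that $m(K_r)\leq Ur$ for
all $r\geq r_1$. Then
\begin{equation}\label{eqEt}
m(E_t)=\int_0^\infty e^{-u}\,m(K_{u\sqrt t})\dd u\leq2U\sqrt t
\qquad(t\geq r_1^2).
\end{equation}

\begin{prop}\label{propheat}
For all $x\in X$, $n\geq1$, $r\geq1$ and $t\geq1$, one has
\begin{align}
P^n(x,K_r)&\leq C\,r/\sqrt n,\label{equpper}\\
|P^n(p_t\circ h)(x)-p_{n+t}(h(x))|&\leq C/\sqrt{tn}.\label{eqsmooth}
\end{align}
\end{prop}

\begin{proof}
We use the identity
\begin{equation}\label{eqduhamel}
P^nH_t-H_{t+n}=\sum_{j=0}^{n-1}P^{n-1-j}(PH_{t+j}-H_{t+j+1})
\end{equation}
and the inequality
\begin{equation}\label{eqsum}
\sum_{j=0}^{n-1}(t+j)^{-3/2}(n-j)^{-1/2}\leq C/\sqrt{tn},
\end{equation}
which is obtained by splitting the sum at $j=n/2$.

Let $r_1\geq1$ and $N\geq1$. In this paragraph, the constants $C$ depend on
neither of them. Consider the finite number
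\[
U=\sup\bigl\{\sqrt{n+1}\;P^n(x,K_r)/r\ \bigm|\ x\in X,\ 0\leq n\leq N,\
r\geq r_1\bigr\}.
\]
Let $1\leq n\leq N$, $r\geq r_1$ and $t=r^2$. By \eqref{eqH2} and \eqref{eqEt},
the $j$-th term in \eqref{eqduhamel} is at most
$CU(t+j)^{-3/2}(n-j)^{-1/2}$. Since $H_{t+n}\leq C/\sqrt n$, we get
\[
P^nH_t\leq\frac C{\sqrt n}\Bigl(1+\frac Ur\Bigr).
\]
By \eqref{eqH1} and \eqref{eqEt}, the quotient $P^n(x,K_r)/r$ satisfies a bound
of the same form. Hence $U\leq C+CU/r_1$. We choose $r_1=2C$, with $C\geq 1$,
and find $U\leq2C$ for every $N$. This proves \eqref{equpper}.

It follows that $P^nE_t\leq C\sqrt{t/(n+1)}$ and
$P^ne^{-\eta h/2}\leq C/\sqrt{n+1}$ for all $n\geq0$. Using \eqref{eqH3} in
\eqref{eqduhamel}, and then \eqref{eqsum}, we get
$|P^nH_t-H_{t+n}|\leq C/\sqrt{tn}$. Together with \eqref{eqH0}, this gives
\eqref{eqsmooth}.
\end{proof}

%5
\section{Merging of Trajectories}\label{secmerge}
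\bq
In this chapter we prove assertion $b)$ (Corollary \ref{corspeed}), and we show
that $P^nf(x)$ depends little on $x$ (Corollary \ref{corlip}).
\eq

\subsection{An Exponential Supermartingale}
\bq
We show that the height is unlikely to fall far below the value predicted by
the cocycle $s$, however often the walk returns to a compact set.
\eq

\begin{prop}\label{propsuper}
There is $\alpha\in(0,1]$ such that, for all $x\in X$, $z\in Z$ and $n\geq0$,
\[
\E\exp\bigl(\alpha\,(s(L_n,z)-h(L_nx)+h(x))\bigr)\leq C .
\]
\end{prop}

\begin{proof}
Set $\rho_*(z,z')=\sum_{n\geq0}\E\,\rho(L_nz,L_nz')^\gamma$. This is a distance
on $Z$. By \eqref{eqLP} one has $\rho_*\leq C\rho^\gamma$, and by construction
\[
\int\rho_*(gz,gz')\dd\mu(g)=\rho_*(z,z')-\rho(z,z')^\gamma .
\]
For $0<\eps\leq1$, consider
\[
U_n=\Phi(L_nx)-s_0(L_n,z)-\eps\,\rho_*(z(L_nx),L_nz).
\]
We write its first increment, as a function of $g=b_1$, in the form
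\begin{align*}
Y={}&\bigl[\Phi(gx)-\Phi(x)-s_0(g,z(x))\bigr]
+\bigl[s_0(g,z(x))-s_0(g,z)\bigr]\\
&-\eps\bigl[\rho_*(z(gx),gz)-\rho_*(z(x),z)\bigr].
\end{align*}
Put $\delta=\rho(z(x),z)^\gamma$. The first bracket has mean $\psi(x)$ and the
second has mean $0$. By \eqref{eqapprox}, the third has mean at most
$-\delta+Ce^{-\gamma h(x)}$. Since $e^{-\gamma h}\leq C_0\psi$, we can fix
$\eps$, independently of $x$ and $z$, so that
\[
\E\,Y\geq\tfrac12\psi(x)+\eps\delta .
\]
On the other hand, the first bracket has $L^1$-norm at most
$e_\Phi(x)\leq C_0\psi(x)$. The other two are bounded by
$C(\delta+e^{-\gamma h(x)})$. As $|Y|\leq C$, we get
\[
\E\,Y^2\leq C(\psi(x)+\delta)\leq C\,\E\,Y .
\]
For $\alpha$ small enough, independent of $x$ and $z$, it follows that
\[
\E\,e^{-\alpha Y}\leq1-\alpha\,\E\,Y+\alpha^2\,\E\,Y^2\leq1 .
\]
By the Markov property, $e^{-\alpha U_n}$ is a supermartingale. This proves the
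proposition, because $U_n-U_0=h(L_nx)-h(x)-s(L_n,z)+O(1)$.
\end{proof}

For an irreducible representation, estimates such as the next ones are
classical; they are called reverse norm control in \cite{ABP1}. The point here
is that the first one holds for all vectors of the reducible space $V$.

\begin{cor}\label{cornorm}
For all $n\geq0$ and all non-zero $v\in V$ and $w'\in W'$, one has
\[
\E\Bigl(\frac{\|A_n\|\,\|v\|}{\|L_nv\|}\Bigr)^\alpha\leq C,\qquad
\E\Bigl(\frac{\|D_n\|\,\|w'\|}{\|D_nw'\|}\Bigr)^\alpha\leq C.
\]
\end{cor}

\begin{proof}
Let $(e_i)$ and $(e'_i)$ be orthonormal bases of $W$ and $W'$. For
$v=w+w'\notin W$, apply Proposition \ref{propsuper} with $x=[v]$ and
$z=([e_i],[w'])$. The integrand is $(\|A_ne_i\|\,\|v\|/\|L_nv\|)^\alpha$.
Summing over $i$ gives the first bound, which extends to $v\in W$ by
continuity.

Next take $x=[Re_1+e'_i]$ and $z=([e_1],[w'])$. As $R\to\infty$, the integrand
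tends to $(\|D_ne'_i\|\,\|w'\|/\|D_nw'\|)^\alpha$. Fatou's lemma and a sum over
$i$ give the second bound.
\end{proof}

From now on we fix $z_0=([e_1],[e_1'])$ and set
\[
M_n=s_0(L_n,z_0),\qquad M_n^-=\min_{0\leq j\leq n}M_j .
\]
By Corollary \ref{cornorm}, the sequence $\log(\|A_n\|/\|D_n\|)-M_n$ is bounded
in $L^2$. By \eqref{eqmart}, $\E\,M_n^2=n\sigma^2+O(1)$. Thus $\sigma^2$ is the
limit announced in Theorem \ref{thmlin}.

\subsection{Using the Second Exterior Power}
\bq
We bound the distance between two trajectories in terms of $M_n^-$.
\eq

Consider a family of non-negative random variables $Y$, indexed by $n$ and
possibly by other parameters. We call it \emph{tame} if
$\E\,Y^{\alpha'}\leq C(n+1)^C$ for some $\alpha'>0$ and some $C$, both
independent of all the parameters. One may always decrease $\alpha'$. By
H\"older's inequality, a product of a fixed number of tame families is tame. A
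sum of $n+1$ members of a tame family is also tame.

For $j\leq n$, write $L_{n,j}=b_n\cdots b_{j+1}$, with diagonal blocks
$A_{n,j}$ and $D_{n,j}$. Set $N_{n,j}=\|A_{n,j}\|\,\|D_{n,j}\|$ and
$N_n=N_{n,0}$.

\begin{lem}\label{lemwedge}
The family $\|\Lambda^2L_n\|/N_n$ is tame.
\end{lem}

\begin{proof}
First, $N_{n,j}N_j/N_n$ is tame. Indeed, condition on $L_j$ and pick $w\in W$
in the image of the unit sphere by $A_j$, with $\|w\|=\|A_j\|$. Then
\[
\frac{\|A_{n,j}\|\,\|A_j\|}{\|A_n\|}\leq\frac{\|A_{n,j}\|\,\|w\|}{\|A_{n,j}w\|},
\]
and Corollary \ref{cornorm} applies to $L_{n,j}$. The same argument works in
$W'$.

Say that a representation $\mathcal E$ of $G$ is \emph{good} if
$\|L_n|_{\mathcal E}\|/N_n$ is tame. Let $\mathcal E_1\subset\mathcal E$ be an
invariant subspace such that $\mathcal E_1$ and
$\mathcal E_2=\mathcal E/\mathcal E_1$ are non-zero and good. Expanding a
product of block triangular matrices, and using that $\Supp\mu$ is compact, we
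get
\[
\|L_n|_{\mathcal E}\|\leq
C\sum_{j=0}^n\|L_{n,j}|_{\mathcal E_1}\|\,\|L_j|_{\mathcal E_2}\| .
\]
By the first paragraph, $\mathcal E$ is good.

The space $\Lambda^2V$ has an invariant filtration with quotients
$\Lambda^2W$, $W\otimes W'$ and $\Lambda^2W'$. It remains to see that these are
good. On $W\otimes W'$, the norm of $L_n$ is $N_n$. On $\Lambda^2W$, we have
\[
\frac{\|\Lambda^2A_n\|}{N_n}\leq\frac{\|\Lambda^2A_n\|}{\|A_n\|^2}\;
\sum_ie^{s(L_n,([e_i],[e_1']))}.
\]
Let $0<\alpha'\leq\gamma/2$. By \eqref{eqgap} and Jensen's inequality, the
moment of order $2\alpha'$ of the first factor is at most $Ce^{-c\alpha'n}$. By
Hoeffding's inequality for the martingales \eqref{eqmart}, that of the second
factor is at most $Ce^{C\alpha'^2n}$. For small $\alpha'$, the Cauchy--Schwarz
inequality shows that the product has a bounded moment of order $\alpha'$. The
case of $\Lambda^2W'$ is symmetric.
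\end{proof}

\begin{prop}\label{propdist}
For all $x,y\in X$, $n\geq1$ and $t\geq0$, one has
\[
\beta\bigl(\rho(L_nx,L_ny)>\exp(M_n^-+h(x)+h(y)+t)\bigr)\leq Cn^Ce^{-ct}.
\]
\end{prop}

\begin{proof}
Write $x=[v_1]$ and $y=[v_2]$, where $v_i=w_i+w_i'$ are unit vectors. Thus
$\|w_1'\|=e^{-h(x)}$ and $\|w_2'\|=e^{-h(y)}$. For $0\leq j\leq n$, let
\[
Y_j=\frac{\|\Lambda^2L_n\|}{N_n}\cdot
\frac{\|D_n\|\,\|w_2'\|}{\|D_nw_2'\|}\cdot
\frac{\|A_{n,j}\|\,\|L_jv_1\|}{\|L_nv_1\|}\cdot
\frac{\|A_j\|}{\|A_je_1\|}\cdot
\frac{\|D_j\|\,\|w_1'\|}{\|D_jw_1'\|}.
\]
The five factors are tame, by Lemma \ref{lemwedge} and Corollary
\ref{cornorm}; for the third one, condition on $L_j$. Using
$\|A_n\|\leq\|A_{n,j}\|\,\|A_j\|$ and $\|D_jw_1'\|\leq\|L_jv_1\|$, we find
\[
\rho(L_nx,L_ny)\leq\frac{\|\Lambda^2L_n\|}{\|L_nv_1\|\,\|D_nw_2'\|}
\leq Y_j\,e^{h(x)+h(y)}\,\frac{\|A_je_1\|}{\|D_j\|}
\leq C\,Y_j\,e^{h(x)+h(y)+M_j}.
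\]
We choose $j$ with $M_j=M_n^-$, and apply Markov's inequality to the tame
family $\sum_{j\leq n}Y_j$.
\end{proof}

\subsection{The Speed of Merging}
\bq
It remains to see that $M_n^-$ is usually of order $-\sqrt n$.
\eq

\begin{lem}\label{lemruin}
For $r\geq0$ and $n\geq1$, one has $\beta(M_n^->-r)\leq C(r+1)/\sqrt n$.
\end{lem}

\begin{proof}
Let $\tau$ be the exit time of $(M_j)$ from $(-r,\sqrt n)$. The centered
variable $M_{\tau\wedge n}$ lies in $[-r-\ell,\sqrt n+\ell]$. Hence
\[
\beta(M_{\tau\wedge n}\geq\sqrt n)\leq(r+\ell)/\sqrt n
\qquad\text{and}\qquad
\E\,M_{\tau\wedge n}^2\leq(r+\ell)(\sqrt n+\ell).
\]
By \eqref{eqmart}, $\sigma^2\,\E(\tau\wedge n)\leq\E\,M_{\tau\wedge n}^2+C$, so
that $\beta(\tau>n)\leq C(r+1)/\sqrt n$. If $M_n^->-r$, then either $\tau>n$ or
$M_{\tau\wedge n}\geq\sqrt n$.
\end{proof}

\begin{cor}\label{corspeed}
For $x,y\in X$ and $0<\eps<1/2$, almost surely
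$\rho(L_nx,L_ny)\leq\exp(-n^{1/2-\eps})$ for all large $n$.
\end{cor}

\begin{proof}
Apply Lemma \ref{lemruin} with $n=2^i$ and $r=n^{(1-\eps)/2}$. By the
Borel--Cantelli lemma and the monotonicity of $M_n^-$, almost surely
$M_n^-\leq-(n/2)^{(1-\eps)/2}$ for all large $n$. We conclude by Proposition
\ref{propdist} with $t=(\log n)^2$, and the Borel--Cantelli lemma again.
\end{proof}

\begin{cor}\label{corlip}
Let $f\in\Cc(X)$ be Lipschitz for $\rho$. There is a constant $C_f$ such that
\[
|P^nf(x)-P^nf(y)|\leq C_f\,\frac{h(x)+h(y)+\log n}{n}
\qquad(x,y\in X,\ n\geq2).
\]
\end{cor}

\begin{proof}
Take for $t$ a large enough multiple of $\log n$, so that the probability in
Proposition \ref{propdist} is at most $C/n$. Let $n'=\lfloor n/2\rfloor$, and
let $\Omega$ be the event $\{M^-_{n'}>-h(x)-h(y)-t-\log n\}$. Outside $\Omega$,
we have $\rho(L_nx,L_ny)\leq1/n$ except on a set of probability $C/n$. The
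complement of $\Omega$ thus contributes at most $C_f/n$ to
$\E\,|f(L_nx)-f(L_ny)|$. As $\Omega$ depends only on $b_1,\dots,b_{n'}$, its
contribution is at most
\[
2\,\beta(\Omega)\,\sup_XP^{n-n'}|f| .
\]
We bound the first factor by Lemma \ref{lemruin} and the second by
\eqref{equpper}.
\end{proof}

%6
\section{The Stationary Radon Measure}\label{secnu}
\bq
In this chapter we prove assertion $c)$ (Propositions \ref{propuniq},
\ref{propexist} and \ref{propgrowth}).
\eq

\subsection{Uniqueness}
\bq
We recover any stationary Radon measure from the trajectories of the walk.
\eq

\begin{prop}\label{propuniq}
Let $m$ be a non-zero stationary Radon measure on $X$. For all $x\in X$ and all
$f,f_1\in\Cc(X)$ with $m(f_1)\neq0$, almost surely
\[
\frac{\sum_{j<n}f(L_jx)}{\sum_{j<n}f_1(L_jx)}
\xrightarrow[n\to\infty]{}\frac{m(f)}{m(f_1)}.
\]
Any two non-zero stationary Radon measures are proportional.
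\end{prop}

\begin{proof}
The map $\Theta(b,x)=((b_2,b_3,\dots),b_1x)$ preserves the measure
$\beta\otimes m$ on $B\times X$. Fix a Lipschitz function $f_0\in\Cc(X)$ with
$f_0\geq\mathbf 1_{K_{r_0}}$. By Proposition \ref{proprec}, for every $x$ we
have $\sum_jf_0(L_jx)=\infty$ almost surely. In particular $m(f_0)>0$.

Let $f\in\Cc(X)$ be Lipschitz. By Theorem \ref{thmHopf}, the ratios
\[
R_n(b,x)=\sum_{j<n}f(L_jx)\Big/\sum_{j<n}f_0(L_jx)
\]
converge almost everywhere to a $\Theta$-invariant function $R$, and
$\int Rf_0\dd(\beta\otimes m)=m(f)$. By Corollary \ref{corspeed}, for all $x$
and $y$, the series $\sum_j\rho(L_jx,L_jy)$ converges almost surely. Thus,
almost surely, $R_n(b,x)$ converges if and only if $R_n(b,y)$ does, and the
limits are then equal. By Fubini's theorem, $R$ is a function of $b$ alone, and
for \emph{every} $x$ the convergence $R_n(b,x)\to R(b)$ holds almost surely.
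The function $R$ is shift invariant, hence constant, and so it equals
$m(f)/m(f_0)$.

Every $f\in\Cc(X)$ is a uniform limit of Lipschitz functions supported in a
fixed compact set. So $R_n\to m(f)/m(f_0)$ for all $f\in\Cc(X)$. This gives the
first assertion. The second follows, because $R_n$ does not depend on $m$.
\end{proof}

\subsection{Existence}
\bq
We obtain $\nu$ as the limit of the rescaled transition probabilities.
\eq

\begin{prop}\label{propexist}
There is a stationary Radon measure $\nu$ on $X$ such that
\begin{equation}\label{eqnu}
\nu(K_r)\leq Cr\quad(r\geq1),\qquad
|\nu(p_t\circ h)-1|\leq C/\sqrt t\quad(t\geq1).
\end{equation}
For every $f\in\Cc(X)$, the functions $\sqrt n\,P^nf$ converge to the constant
$p_1(0)\,\nu(f)$, uniformly on compact sets.
\end{prop}

\begin{proof}
Let $(x_n)$ be a sequence in a compact subset of $X$. By \eqref{equpper}, the
measures $\sqrt n\,P^n(x_n,\cdot)$ form a vaguely relatively compact sequence,
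and each limit point $m$ satisfies $m(K_r)\leq Cr$. For Lipschitz
$f\in\Cc(X)$, Corollary \ref{corlip} gives
\[
P^{n+1}f(x_n)-P^nf(x_n)=\int\bigl(P^nf(gx_n)-P^nf(x_n)\bigr)\dd\mu(g)
=O\Bigl(\frac{\log n}n\Bigr).
\]
Hence $m(Pf)=m(f)$, and $m$ is stationary. The function $p_t\circ h$ has
Gaussian decay, so \eqref{equpper} allows us to pass to the limit in
\eqref{eqsmooth}. We get $|m(p_t\circ h)-p_1(0)|\leq C/\sqrt t$.

In particular $m\neq0$. By Proposition \ref{propuniq}, all these limit points,
for all choices of $(x_n)$, are proportional. Letting $t\to\infty$ shows that
they are equal. We set $\nu=m/p_1(0)$.
\end{proof}

\subsection{The Mass of Large Balls}
\bq
We integrate the Taylor formula against $\nu$.
\eq

\begin{prop}\label{propgrowth}
One has $\nu(K_r)=r+O(1)$ for $r\geq0$.
\end{prop}

\begin{proof}
By \eqref{eqnu}, the functions $\psi$, $\Phi\psi$ and $e_\Phi$ are
$\nu$-integrable. Suppose that $F$ and its first three derivatives decay
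exponentially at $+\infty$, and that $0\leq F''\leq1$. Then $F[\Phi]$ is
$\nu$-integrable, so $\nu(PF[\Phi]-F[\Phi])=0$. Lemma \ref{lemtaylor} gives
\begin{equation}\label{eqflux}
\Bigl|\nu(F'(\Phi)\psi)+\frac{\sigma^2}2\,\nu(F''(\Phi))\Bigr|
\leq C+C_1\,\nu\Bigl(\sup_{|u-\Phi|\leq\ell}|F'''(u)|\Bigr).
\end{equation}
We make two choices of $F''$. Each time, $F'$ and $F$ are the successive
primitives which vanish at $+\infty$.

First take $F''(u)=1/\cosh(\eps(u-r))$, with $\eps>0$ fixed so that
$C_1\eps e^{\eps\ell}\leq\sigma^2/4$. Then $|F'|\leq\pi/\eps$, and the supremum
in \eqref{eqflux} is at most $\eps e^{\eps\ell}F''(\Phi)$. Hence
$\nu(F''(\Phi))\leq C$, and therefore
\begin{equation}\label{eqshell}
\nu\{|\Phi-r|\leq1\}\leq C\qquad(r\in\R).
\end{equation}

Next take $F''(u)=\zeta(u-r)$, where $r\geq0$ and $\zeta$ is a fixed smooth
non-increasing function, equal to $1$ on $(-\infty,0]$ and to $0$ on
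$[1,\infty)$. For $u\geq0$, one has $|F'(u)+r|\leq u+1$. So
$\nu(F'(\Phi)\psi)=-r\,\nu(\psi)+O(1)$. By \eqref{eqshell}, the right side of
\eqref{eqflux} is bounded and $\nu(F''(\Phi))=\nu(K_r)+O(1)$. Thus
$\nu(K_r)=\kappa r+O(1)$, with $\kappa=2\nu(\psi)/\sigma^2$. Finally,
\[
\nu(p_t\circ h)=-\int_0^\infty p_t'(r)\,\nu(K_r)\dd r=\kappa+O(t^{-1/2}),
\]
and \eqref{eqnu} gives $\kappa=1$.
\end{proof}

%7
\section{Limit Theorems}\label{seclimit}
\bq
In this chapter we prove assertion $d)$ and Corollary \ref{corocc} on
$X_{V,W}$. This completes the proof of Theorem \ref{thmlin}.
\eq

\subsection{Uniformity in the Starting Point}
\bq
We extend Proposition \ref{propexist} to starting points which go to infinity.
\eq

\begin{prop}
For $f\in\Cc(X)$, one has
$\sup_{x\in X}\sqrt n\,|P^nf(x)-p_n(h(x))\nu(f)|\to0$.
\end{prop}

\begin{proof}
Let $n_i\to\infty$ and $x_i\in X$. By \eqref{equpper}, after passing to a
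subsequence, we may assume that $\sqrt{n_i}\,p_{n_i}(h(x_i))$ converges to some
$\kappa\in[0,p_1(0)]$. We may also assume that, for each $j\geq0$, the measures
$\sqrt{n_i}\,P^{n_i-j}(x_i,\cdot)$ converge vaguely to a measure $m_j$. It is
enough to prove that $m_0=\kappa\nu$.

By construction $\mu*m_{j+1}=m_j$. By Proposition \ref{propheat}, we have
$m_j(K_r)\leq Cr$ and $|m_j(p_t\circ h)-\kappa|\leq C/\sqrt t$, for all $j$ and
all $r,t\geq1$. Let $\theta\geq0$ be the largest number such that
$m_j\geq\theta\nu$ for all $j$. Letting $t\to\infty$ and using \eqref{eqnu}, we
see that $\theta\leq\kappa$. The non-negative measures $m_j'=m_j-\theta\nu$
satisfy
\begin{equation}\label{eqentrance}
\mu*m'_{j+1}=m_j',\qquad m_j'(K_r)\leq Cr,\qquad
|m_j'(p_t\circ h)-(\kappa-\theta)|\leq C/\sqrt t .
\end{equation}

{\bf First step: $\theta=\kappa$.} We use a Doeblin type minorization. Suppose
that $\theta<\kappa$. By the second property in \eqref{eqentrance}, there is
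$R\geq1$ such that the set $\{h>R\sqrt t\}$ contributes at most
$(\kappa-\theta)/4$ to $m_j'(p_t\circ h)$, for all $j$ and $t\geq1$. By the
third one, $p_t(0)\,m_j'(K_{R\sqrt t})\geq(\kappa-\theta)/2$ for large $t$.
Hence there is $c'>0$ such that $m_j'(K_r)\geq c'r$ for all large $r$,
uniformly in $j$.

By Proposition \ref{proprec}, there is $\eps>0$ such that
$\beta(T_y\leq n/2)\geq1/2$ when $n$ is large and $y\in K_{\eps\sqrt n}$. Let
$f\in\Cc(X)$ be non-negative. We apply the Markov property at time $T_y$, and
Proposition \ref{propexist} on $K_{r_0}$. This gives
\[
P^nf\geq\frac{p_1(0)\nu(f)-o(1)}{2\sqrt n}\qquad\text{on }K_{\eps\sqrt n}.
\]
Since $m_j'(f)=m'_{j+n}(P^nf)$, letting $n\to\infty$ gives
$m_j'(f)\geq\frac12c'\eps\,p_1(0)\,\nu(f)$ for all $j$ and $f$. This
contradicts the maximality of $\theta$.

{\bf Second step: $m_j'=0$.} Let $r_1\geq1$, and consider the finite number
\[
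U=\sup\{m_j'(K_r)/r\mid j\geq0,\ r\geq r_1\}.
\]
Let $r\geq r_1$ and $t=r^2$. By \eqref{eqH2} and \eqref{eqEt},
\[
m_j'(H_t)-m'_{j+n}(H_{t+n})
=\sum_{i=0}^{n-1}m'_{j+i+1}(PH_{t+i}-H_{t+i+1})
\leq CU\sum_{i\geq0}(t+i)^{-3/2}\leq\frac{CU}r .
\]
Because $\theta=\kappa$, it follows from \eqref{eqentrance} and \eqref{eqH0}
that $m'_{j+n}(H_{t+n})\to0$ as $n\to\infty$. So $m_j'(H_t)\leq CU/r$. By
\eqref{eqH1} and \eqref{eqEt}, we get $m_j'(K_r)\leq CU$. Hence
$U\leq CU/r_1$, with $C$ independent of $r_1$. For large $r_1$ this forces
$U=0$. Therefore $m_0=\kappa\nu$.
\end{proof}

\subsection{Occupation Times}
\bq
We conclude with the moment method of Darling and Kac \cite{DK}.
\eq

\begin{proof}[Proof of Corollary \ref{corocc} on $X_{V,W}$]
The first assertion is Proposition \ref{propuniq}. In view of it, we need only
prove the second for one function $f\geq0$ with $\nu(f)>0$. Let
$\kappa=p_1(0)\nu(f)$. By Proposition \ref{propexist}, we have
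$P^if=(\kappa+o(1))\,i^{-1/2}$ uniformly on $\Supp f\cup\{x\}$.

Expand the $p$-th power of $\sum_{j<n}f(L_jx)$ as a sum over times
$j_1\leq\dots\leq j_p$, and apply the Markov property at each of them. For
fixed $I$, the terms in which one of the gaps $i_1=j_1$, $i_2=j_2-j_1,\dots$ is
at most $I$ contribute $O(n^{(p-1)/2})$. Therefore
\[
\E\Bigl(\sum_{j<n}f(L_jx)\Bigr)^p\sim
p!\,\kappa^p\sum_{\substack{i_1,\dots,i_p\geq1\\ i_1+\dots+i_p<n}}
(i_1\cdots i_p)^{-1/2}
\sim\frac{p!\,(\kappa\sqrt{\pi n})^p}{\Gamma(1+p/2)},
\]
where $\Gamma(\cdot)$ is here Euler's function. Since
$\E|\mathcal N|^p=p!\,2^{-p/2}/\Gamma(1+p/2)$, the normalized moments converge
to those of $\kappa\sqrt{2\pi}\,|\mathcal N|=\frac2\sigma\nu(f)|\mathcal N|$.
This law is determined by its moments.
\end{proof}

%A
\appendix
\section{Results Used in the Proofs}\label{secapp}
\bq
This appendix states the published theorems on which we rely.
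\eq

\subsection{Products of Random Matrices}

\begin{thm}[Le Page, Furstenberg]\label{thmLP}
Let $\mu$ be a Zariski dense probability measure with compact support on a
Zariski connected real algebraic group, and let $\mathcal E$ be an irreducible
proximal representation of this group.\\
a) For every small enough $\gamma>0$, there are $C,c>0$ such that
$\E\,\rho(L_n\xi,L_n\xi')^\gamma\leq Ce^{-cn}\rho(\xi,\xi')^\gamma$ for all
$\xi,\xi'\in\PP(\mathcal E)$ and $n\geq0$.\\
b) For every stationary probability measure $m$ on $\PP(\mathcal E)$, the top
Lyapunov exponent is $\iint\log(\|gv\|/\|v\|)\dd\mu(g)\dd m([v])$.
\end{thm}

The semigroup $\Gamma$ is strongly irreducible by Zariski connectedness, and it
is proximal by the theorem of Goldsheid and Margulis \cite{GM}. For such
semigroups, see \cite{LeP} or \cite[Chap. V]{BL} for $a)$, and
\cite[Thm 4.28]{BQ} for $b)$.

\begin{thm}[Furstenberg and Kifer \cite{FK}]\label{thmFK}
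Let $\mu$ be a probability measure with compact support on $\mathrm{GL}(V)$,
with top Lyapunov exponent $\lambda_V$. There is a proper $\Gamma$-invariant
subspace of $V$ such that, for every $v$ outside it,
$\frac1n\log\|L_nv\|\to\lambda_V$ almost surely. If $W$ is a non-zero proper
invariant subspace, then $\lambda_V=\max(\lambda_W,\lambda_{V/W})$.
\end{thm}

\begin{thm}[Benoist and Bru\`ere {\cite[Thm 1.6]{BB}}]\label{thmBB}
Under the hypotheses of Theorem \ref{thmlin}, there is no stationary
probability measure on $X_{V,W}$.
\end{thm}

\subsection{The Ratio Ergodic Theorem}

\begin{thm}[Hopf]\label{thmHopf}
Let $\Theta$ be a measure preserving map of a $\sigma$-finite measure space
$(\Omega,m)$. Let $f,f_0\in L^1(m)$, with $f_0\geq0$ and
$\sum_jf_0\circ\Theta^j=\infty$ almost everywhere. Then
$\sum_{j<n}f\circ\Theta^j/\sum_{j<n}f_0\circ\Theta^j$ converges almost
everywhere to a $\Theta$-invariant function $R$, and
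$\int Rf_0\dd m=\int f\dd m$.
\end{thm}

The assumption on $f_0$ makes $\Theta$ conservative, see \cite[\S1.1]{Aar}. For
the theorem in this form, see \cite{Zw}.

\end{document}
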